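# Anderson localisation at all energies in waveguides with random walls: a domain mapping approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Dirichlet Laplacian on an infinite strip or tube whose wall is displaced by bumps with independent random amplitudes. We prove that almost surely it has pure point spectrum with exponentially decaying eigenfunctions at all energies, in every dimension and for arbitrarily weak disorder. Dynamical localisation holds away from a discrete set of energies. The same conclusions hold for the continuum Anderson model on a strip or cylinder. The proof pulls the random guide back to a straight one. On this fixed domain we derive a tail bound for the Green's function that is independent of the length of the guide, and we show that rare stretches of wall reflect all propagating modes at once.

## 1. Introduction

The walls of a quantum wire or a microwave guide are never exactly straight. Each imperfection reflects a small part of an incoming wave. In a long guide these reflections are expected to suppress transmission entirely, however weak the roughness and however high the frequency. In spectral terms, the Laplacian on an infinite guide with random walls should have a basis of exponentially decaying eigenfunctions.

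Rigorous work has followed two lines. The first uses products of random matrices. It gives localisation at all energies on the line [6, 9] and on lattice strips [11, 13], and it extends to certain continuum models with finitely many channels; see the survey [4]. A continuum waveguide, however, has infinitely many transverse modes and unbounded transfer operators.

The second line uses multiscale analysis [7, 8] or fractional moments [1], and in the continuum it applies near spectral edges. The closest earlier result belongs to this line: Kleespies and Stollmann [10] proved localisation near the bottom of the spectrum for a strip with a random polygonal wall. Borisov and Veselić [3] obtained low-energy initial length scale estimates for randomly shifted and curved guides. To our knowledge, localisation at all energies has remained open, both for random walls and for an alloy-type potential on a continuum strip. Theorem 2.1 proves it for both.

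Our starting point is the domain mapping method [17], in the form used by Church, Djurdjevac and Elliott [5]. There a random boundary is written as a graph over a fixed surface, the displacement is blended into the bulk, and the equation is pulled back in order to compute moments of its solution. A related change of variables underlies the asymptotic study of random waveguides in [2]. We use the pull-back to place solutions for *different* realisations of the wall in one function space. Testing two such solutions against each other shows that resonant amplitudes are scarce. The resulting bound plays the role of the a priori estimate of [1], without linear dependence on the disorder or a covering condition.

The pull-back also lets us construct Bragg mirrors, by a rigorous version of coupled-wave theory [12]. The idea of deducing spectral information from sparse barriers goes back to [15, 16]. Our final step adapts the two-box argument of [7, 8].

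Section 2 describes the random geometries and states the theorem. Section 3 contains the computations for the pulled-back problem. The Green's function is estimated in Section 4, and the mirrors are built in Section 5. Section 6 combines these results.

## 2. The domain mapping method for random waveguides

### 2.1. Notation for the disorder

Let $D\subset\mathbb R^d$, $d\ge1$, be bounded, open and connected. The reference domain is $W_0=\mathbb R\times D$, with points $(x,y)$. We write $\lambda_1<\lambda_2<\cdots$ for the distinct Dirichlet eigenvalues of $D$ and $X_m$ for the corresponding real eigenspaces.

**Assumption 2.1.** The amplitudes $\omega=(\omega_j)_{j\in\mathbb Z}$ are independent with common law $\mu$. This law has a bounded density. Its support lies in a compact interval $K$ and contains a neighbourhood of $0$.

Fix an integer $r\geq1$. A *profile* is a bounded function $f$ that vanishes for $|x|\ge r$. We write $f_j$ for its translate by $j$ in the variable $x$, and $f_\omega=\sum_j\omega_jf_j$.

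### 2.2. Geometric settings

**Geometric setting 1 (Planar strip).** Let $D=(0,\varrho)$. Let $h^\pm(x)\ge0$ be Lipschitz profiles, not both zero, such that $\varrho+h^+_\omega+h^-_\omega$ has a positive lower bound on $\mathbb R\times K^{\mathbb Z}$. Set
$$W(\omega)=\{(x,y):-h^-_\omega(x)<y<\varrho+h^+_\omega(x)\},\qquad \xi=\bar y\,h^+-(1-\bar y)h^-,$$
where $\bar y=\min\{1,\max\{0,y/\varrho\}\}$.

**Geometric setting 2 (Graph-like tube).** Let $\partial D$ be $C^2$ with outer normal $\nu$. Choose $\delta_0$ such that $y=y_0+s\nu(y_0)$, $y_0\in\partial D$, defines $C^1$ coordinates on a neighbourhood of $\{|s|\le\delta_0\}$. Let $h(x,y_0)\ge0$ be a nonzero Lipschitz profile with $\sup_{\omega\in K^{\mathbb Z}}\|h_\omega\|_\infty<\delta_0$. The guide $W(\omega)$ is the region enclosed by the graph $\{(x,y_0+h_\omega(x,y_0)\nu(y_0))\}$. Set
$$\xi(x,y)=(1-|s|/\delta_0)\,h(x,y_0)\,\nu(y_0)\quad\text{for }|s|\le\delta_0,$$
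and $\xi=0$ elsewhere.

In both settings the domain mapping is
$$\phi_\omega(x,y)=\big(x,\ y+\xi_\omega(x,y)\big).$$
On each transverse line or normal segment it is increasing and piecewise linear, with slopes bounded above and away from zero. Hence it is a bi-Lipschitz homeomorphism of $\mathbb R^{1+d}$ that maps $W_0$ onto $W(\omega)$. The Lipschitz bounds are uniform for $\omega\in K^{\mathbb Z}$, and they persist if $K$ is slightly enlarged.

### 2.3. Model problems and the main result

**Problem 1 (Random wall).** $H_\omega$ is the Dirichlet Laplacian $-\Delta$ on $W(\omega)$, in either geometric setting. We put $V_\omega=0$.

**Problem 2 (Random potential).** $H_\omega=-\Delta+V_\omega$ on $W_0$, with Dirichlet conditions. Here $V_\omega=\sum_j\omega_jv_j$, and the measurable profile $v\ge0$ is positive on some nonempty open subset of $W_0$. We put $W(\omega)=W_0$ and $\phi_\omega=\mathrm{id}$.

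The *cell* $p\in\mathbb Z$ is the part of the guide where $p<x<p+1$. Its indicator function is $\chi_p$, and $\|u\|_p=\|\chi_pu\|_{L^2}$.

**Theorem 2.1 (Localisation).** *Consider Problem 1 or Problem 2 under Assumption 2.1. There is a deterministic set $\mathcal E\subset\mathbb R$, finite in every bounded interval, such that the following hold.*

1. *Almost surely, $\sigma(H_\omega)\supset[\lambda_1,\infty)$ and $H_\omega$ has an orthonormal basis of eigenfunctions. Every eigenfunction $\psi$ satisfies $\|\psi\|_p\le Ce^{-\gamma|p|}$ for some $C,\gamma>0$.*
2. *For every compact $I\subset\mathbb R\setminus\mathcal E$ there are $C,c>0$ such that*
$$\mathbb E\Big[\sup_F\|\chi_pF(H_\omega)\chi_q\|\Big]\le Ce^{-c\sqrt{|p-q|}}\qquad(p,q\in\mathbb Z).\tag{2.1}$$
*The supremum is over Borel functions $F$ with $|F|\le1$ that vanish outside $I$.*

Taking $F(E)=e^{-itE}1_I(E)$ in (2.1) bounds every position moment of the evolution uniformly in time.

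**Remark 2.1.** The polygonal wall of [10] is Setting 1 with one profile equal to the hat function and the other zero. The translates of the hat function sum to one, so shifting $\mu$ only changes $\varrho$. For that model the theorem therefore covers every bounded density whose support contains an interval.

## 3. Computations for the pull-back onto the straight guide

From now on energies lie in a fixed bounded interval. Constants may depend on this interval and on the model, but not on $\omega$ or on the length of the guide.

### 3.1. The reformulated problem

For an interval of integers $\Lambda=[a,b]$, let $W_\Lambda$ be the part of $W(\omega)$ where $a<x<b+1$. Let $H_\Lambda$ be the Dirichlet realisation of $-\Delta+V_\omega$ on $W_\Lambda$, and set
$$G_\Lambda(p,q)=\|\chi_p(H_\Lambda-E)^{-1}\chi_q\|,$$
with $G_\Lambda=\infty$ if $E\in\sigma(H_\Lambda)$. The operator $H_\Lambda$ depends only on the $\omega_j$ with $j\in[a-r,b+r]$.

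A real function $u$ *solves the equation on $\Lambda$ with source $f$* if it is square integrable on each cell,
$$(-\Delta+V_\omega-E)u=f\quad\text{in }W_\Lambda,$$
and $\zeta(x)u\in H^1_0(W_\Lambda)$ for all $\zeta\in C_c^\infty(a,b+1)$. It *vanishes at an end* if $\zeta$ may be nonzero at that end. A *solution* means the case $f=0$.

Write $\hat u=u\circ\phi_\omega$ and $J_\omega=\det\nabla\phi_\omega$. Changing variables turns the equation into $A_{\omega,E}(\hat u,\psi)=\int\hat f\psi J_\omega$, where
$$A_{\omega,E}(\hat u,\psi)=\int_{W_0}\Big[(\nabla\phi_\omega^\top\nabla\phi_\omega)^{-1}\nabla\hat u\cdot\nabla\psi+(V_\omega-E)\hat u\psi\Big]J_\omega .$$
The space of test functions no longer depends on $\omega$.

The form is symmetric, bounded and uniformly elliptic. At each point its coefficients depend on at most $2r$ amplitudes. Since $\nabla\phi_\omega$ and $V_\omega$ are affine in $\omega$, this dependence is smooth, with first and second derivatives bounded in $L^\infty$. We put
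$$B^j_{\omega,E}=\partial_{\omega_j}A_{\omega,E}.$$
This form involves only the region $|x-j|<r$. All forms are extended bilinearly to complex functions.

### 3.2. Local estimates

**Lemma 3.1 (Compactness).** *Let $N=[a,b]$ be fixed, and let $Y'\Subset Y''\Subset(a,b+1)$ be open intervals. For $l=1,2$, let $u_l$ solve the equation on $N$ with data $(\omega^l,E_l,f_l)$. Suppose that all cell norms are at most $M$ and that $\|f_l\|\le\eta\le1$. Then $\|\hat u_l\|_{H^1(Y''\times D)}\le C$, and*
$$\|\hat u_1-\hat u_2\|_{H^1(Y'\times D)}\le C\Big(\|\hat u_1-\hat u_2\|_{L^2(Y''\times D)}+\max_{a-r\le j\le b+r}|\omega_j^1-\omega_j^2|+|E_1-E_2|+\eta\Big).\tag{3.1}$$
*Here $C$ may depend on $M$ and on the intervals. If the functions vanish at an end, then $Y'$ and $Y''$ may reach that end.*

*Consequently, along a sequence of such functions with $\eta\to0$, a subsequence of the data and pull-backs converges. The pull-backs converge in $H^1(Y'\times D)$ for every such $Y'$, and their limit is the pull-back of a solution.*

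*Proof.* Test the equation with $\zeta^2\hat u_l$, where $\zeta(x)$ is a cutoff. This gives the first bound, which is Caccioppoli's inequality. For (3.1), subtract the two equations and test with $\zeta^2(\hat u_1-\hat u_2)$. The difference of the coefficients is controlled by the difference of the data. Rellich's theorem, applied after extension by zero across the wall, gives the last assertion. ∎

**Lemma 3.2 (Poisson inequality).** *There is $C_1\ge1$ such that, if $E\notin\sigma(H_\Lambda)$ and $u$ is a solution on $\Lambda=[a,b]$, then*
$$\|u\|_p\le C_1\big(G_\Lambda(p,a)\|u\|_a+G_\Lambda(p,b)\|u\|_b\big)\qquad(a<p<b).$$
*If $u$ vanishes at an end, the corresponding term may be omitted.*

*Proof.* Choose a cutoff $\zeta(x)$ that changes from $0$ to $1$ in the middle third of each end cell. No cutoff is needed at an end where $u$ vanishes. Then $(H_\Lambda-E)(\zeta u)=-2\zeta'\partial_xu-\zeta''u$. By Caccioppoli's inequality, the norm of the right-hand side in each end cell is bounded by a constant times the norm of $u$ in that cell. ∎

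The heat kernel of $H_\Lambda$ at time one is bounded by $e^{\|V_\omega\|_\infty}$ times the free heat kernel. Hence an orthonormal eigenbasis of $H_\Lambda$ satisfies
$$\sum_{\psi:\ E_\psi\le E_+}\|\psi\|_p^2\le C(E_+).\tag{3.2}$$
In particular, $H_\Lambda$ has at most $C(E_+)|\Lambda|$ eigenvalues below $E_+$.

### 3.3. The derivative with respect to one amplitude

**Lemma 3.3 (Strict monotonicity).** *Let $u\ne0$ be a solution on an interval $\Lambda\supset[j-r-1,j+r]$. Then $B^j_{\omega,E}(\hat u,\hat u)$ is negative in Problem 1 and positive in Problem 2.*

*Proof.* In Problem 2 the quantity equals $\int v_ju^2$. It is positive by unique continuation: a function with $|\Delta u|\le C|u|$ on a connected open set that vanishes on a ball vanishes identically [14, Theorem XIII.63].

For Problem 1, extend $u$ and $\hat u$ by zero across the wall. Let $Q(u,\psi)=\int(\nabla u\cdot\nabla\psi-Eu\psi)$, with the integral taken over $|x-j|<r+\frac12$. For small $s>0$, let $\omega^s$ be obtained from $\omega$ by decreasing $\omega_j$ by $s$. Put
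$$u^s=\hat u\circ\phi_{\omega^s}^{-1},\qquad z_s=u^s-u.$$
We have $W(\omega^s)\subset W(\omega)$, and $z_s=0$ for $|x-j|\ge r$. Thus $z_s$ is an admissible test function and $Q(u,z_s)=0$. It follows that
$$Q(z_s,z_s)=Q(u^s,u^s)-Q(u,u)=-sB^j_{\omega,E}(\hat u,\hat u)+O(s^2).$$
The map $s\mapsto\phi_{\omega^s}^{-1}(x,y)$ is uniformly Lipschitz. Integrating along it, first for smooth $\hat u$ and then by density, gives $\|z_s\|_{L^2}=O(s)$. Therefore
$$\|\nabla z_s\|_{L^2}^2=-sB^j_{\omega,E}(\hat u,\hat u)+O(s^2),\tag{3.3}$$
and so $B^j_{\omega,E}(\hat u,\hat u)\le0$.

Suppose that equality holds. Take a small ball $O$ centred at a point of the wall where the $j$th profile is positive. Let $\mathrm d$ be the distance to the complement of $W(\omega)$. For a small fixed $c>0$, the layer $O\cap\{0<\mathrm d<cs\}$ has volume $O(s)$ and does not meet $W(\omega^s)$. On this layer $z_s=-u$, so by (3.3) the $L^2$ norm of $\nabla u$ there is $O(s)$.

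For $\psi\in C_c^\infty(O)$, test the equation with $\psi\min\{1,\mathrm d/(cs)\}$. The term containing the gradient of the cutoff is $O(s^{-1}\cdot s^{1/2}\cdot s)$. Letting $s\to0$ gives $Q(u,\psi)=0$.

Hence the zero extension of $u$ solves the Helmholtz equation on the connected set $O\cup W_\Lambda$. It is analytic there and vanishes on an open subset, so $u=0$. This is a contradiction. ∎

## 4. A bound for the Green's function that is uniform in the length of the guide

Put $R=2r+2$. In this section $\Lambda$ is either $\mathbb Z$ or a finite interval with at least $R$ elements.

For $p\in\Lambda$, let $j(p)$ be the integer $j$ nearest to $p$ such that $[j-r-1,j+r]\subset\Lambda$. This interval is contained in
$$N(p)=\Lambda\cap[p-R,p+R].$$

**Definition 4.1.** Let $p,q\in\Lambda$ and $\eta\ge0$. We call $\omega$ *$(p,q,\eta)$-resonant* if there are a real $u\in H_0^1(W_\Lambda)$ and a source $f$ supported in cell $q$ such that
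$$(H_\Lambda-E)u=f,\qquad\|f\|\le\eta,\qquad\|u\|_p=1,\qquad\|u\|_n\le2^R\quad(n\in N(p)\cup\{q\}).$$

No bound is imposed on $u$ in the remaining cells.

**Lemma 4.1 (Scarcity of resonant amplitudes).** *Fix $E$ and all amplitudes except $t=\omega_{j(p)}$. The set of $t\in K$ for which $\omega$ is $(p,q,\eta)$-resonant is covered by at most $C$ intervals of length $C\eta$. The constant is independent of $\Lambda,p,q$ and of the fixed amplitudes.*

*Proof.* Write $j=j(p)$. We first claim that there are $c_0,\eta_0>0$ such that every $u$ in Definition 4.1 with $\eta\le\eta_0$ satisfies
$$|B^j_{\omega,E}(\hat u,\hat u)|\ge c_0.\tag{4.1}$$
If not, take a sequence along which both $\eta$ and the left-hand side tend to zero, and translate so that $p=0$. There are only finitely many possibilities for $j$ and $N(p)$, so we may fix them along a subsequence.

Cell $p$ is either an inner cell of $N(p)$ or an end cell of $\Lambda$, and in the second case $u$ vanishes at that end. Lemma 3.1 therefore gives a limiting solution on $N(p)$ with $\|u\|_p=1$ and $B^j(\hat u,\hat u)=0$. This contradicts Lemma 3.3 and proves (4.1).

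Since $K$ is bounded, it suffices to treat small $\eta$. For each resonant $t$ choose a pair $u_t,f_t$, and write $A_t$ and $B_t^j$ for the corresponding forms. Let
$$Y'=(j-r,j+r),\qquad Y''=(j-r-\tfrac12,j+r+\tfrac12).$$
The functions $\hat u_t$ are uniformly bounded in $H^1(Y''\times D)$. Given $\varepsilon>0$, Rellich's theorem lets us split the resonant values into at most $C(\varepsilon)$ classes, within each of which
$$|t-t'|+\|\hat u_t-\hat u_{t'}\|_{L^2(Y''\times D)}\le\varepsilon.$$
By (3.1), two members of one class satisfy $\|\hat u_t-\hat u_{t'}\|_{H^1(Y'\times D)}\le C(\varepsilon+\eta)$. Since $A_t-A_{t'}$ involves only $Y'\times D$,
$$(A_t-A_{t'})(\hat u_t,\hat u_{t'})=(t-t')\big[B_t^j(\hat u_t,\hat u_t)+O(\varepsilon+\eta)\big].\tag{4.2}$$

On the other hand, the two pull-backs belong to the same space, so each is a test function for the equation of the other. By symmetry of the forms,
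$$(A_t-A_{t'})(\hat u_t,\hat u_{t'})=\int\hat f_t\hat u_{t'}J_t-\int\hat f_{t'}\hat u_tJ_{t'}=O(\eta),$$
where we used the bounds in cell $q$.

Fix $\varepsilon$ and decrease $\eta_0$ so that the error term in (4.2) is at most $c_0/2$. Then (4.1) gives $|t-t'|\le C\eta$ within each class. ∎

**Proposition 4.1 (Uniform tail bound).** *Let the $\omega_j\in K$ be independent, not necessarily identically distributed, with densities bounded by $\rho$. Then a fixed $E$ is almost surely not an eigenvalue of $H_\Lambda$. If $\Lambda$ is finite, then for all $p_0,q_0\in\Lambda$ and $s,\eta>0$,*
$$\mathbb P\big(G_\Lambda(p_0,q_0)>s\big)\le C\rho/s,\tag{4.3}$$
$$\mathbb P\big(\operatorname{dist}(E,\sigma(H_\Lambda))<\eta\big)\le C\rho|\Lambda|^3\eta.\tag{4.4}$$

*Proof.* If $E$ is an eigenvalue, normalise a real eigenfunction in a cell $p$ where its norm is largest. Then $\omega$ is $(p,p,0)$-resonant. The set of such $\omega$ is $\sigma$-compact, by weak compactness of bounded sets in $H^1_0$. It has probability zero by Lemma 4.1 and Fubini's theorem. A countable union over $p$ proves the first assertion.

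Now let $\Lambda$ be finite, and suppose that $s<G_\Lambda(p_0,q_0)<\infty$. Define
$$m(p,q)=\max\big\{\operatorname{dist}(p,\{p_0,q_0\}),\ \operatorname{dist}(q,\{p_0,q_0\})\big\}.$$
Let $(p,q)$ be the lexicographically first pair that maximises $2^{-m(p,q)}G_\Lambda(p,q)$. Comparison with $(p_0,q_0)$ gives
$$G_\Lambda(p,q)>2^{m(p,q)}s.$$
For $n\in N(p)\cup\{q\}$ we have $m(n,q)\le m(p,q)+R$, and hence
$$G_\Lambda(n,q)\le2^RG_\Lambda(p,q).$$

Choose a real source $f$ attaining the norm of the compact operator $\chi_p(H_\Lambda-E)^{-1}\chi_q$. Scale it so that $u=(H_\Lambda-E)^{-1}f$ has $\|u\|_p=1$. The two preceding inequalities show that $\omega$ is $(p,q,2^{-m(p,q)}/s)$-resonant.

For each pair $(p,q)$, integrate first in $\omega_{j(p)}$ and apply Lemma 4.1. Summing over pairs gives
$$\mathbb P\big(G_\Lambda(p_0,q_0)>s\big)\le\frac{C\rho}{s}\sum_{m\ge0}(4m+2)^22^{-m},$$
which is (4.3). Finally, (4.4) follows from $\|(H_\Lambda-E)^{-1}\|\le|\Lambda|\max_{p,q}G_\Lambda(p,q)$ and a union bound. ∎

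## 5. Construction of Bragg mirrors for all propagating modes

### 5.1. The exceptional energies

Let $E\notin\{\lambda_m\}$. The channel $m$ is *open* if $\lambda_m<E$. For open channels put $k_m=\sqrt{E-\lambda_m}$, and let $\mathcal K$ be the finite set of all $\pm k_m$.

Project a solution in the straight guide onto each $X_m$. This shows that every solution on $\mathbb Z$ with $\omega=0$ and bounded cell norms has the form
$$u=\sum_{\kappa\in\mathcal K}e^{i\kappa x}\alpha_\kappa(y),\qquad\alpha_{\pm k_m}\in X_m\otimes\mathbb C.\tag{5.1}$$

Let $S_m(k)$ be the matrix, in a real orthonormal basis of $X_m$, of the symmetric bilinear form
$$(\alpha,\beta)\mapsto B^0_{0,\lambda_m+k^2}\big(e^{ikx}\alpha,\ e^{ikx}\beta\big).$$
Its entries are entire in $k$, and $S_m(-k)=\overline{S_m(k)}$ for real $k$.

**Definition 5.1.** The set $\mathcal E$ consists of the thresholds $\lambda_m$ and of all other energies at which one of the following conditions fails.

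- **(N1)** $S_m(k_m)$ is invertible for every open channel.
- **(N2)** If $\kappa,\kappa',\kappa''\in\mathcal K$ and $\kappa+\kappa'-2\kappa''\in2\pi\mathbb Z$, then $\kappa=\kappa'=\kappa''$.

**Lemma 5.1.** *Every bounded interval contains only finitely many points of $\mathcal E$.*

*Proof.* Each $\alpha\in X_m$, regarded as a function independent of $x$, is a solution at energy $\lambda_m$. Lemma 3.3 shows that $S_m(0)$ is definite. Thus $\det S_m$ is a nonzero entire function, and (N1) fails only on a locally finite set.

Unless the three wavenumbers coincide, $\kappa+\kappa'-2\kappa''=\sum_ln_lk_l$ with integers $n_l$ that are not all zero. Let $m$ be the largest index with $n_m\ne0$. As a function of $k=k_m$, the sum equals
$$n_mk+\sum_{l<m}n_l\sqrt{k^2+\lambda_m-\lambda_l}.$$
This function is real analytic on $\mathbb R$ and has derivative $n_m$ at zero. It therefore takes values in $2\pi\mathbb Z$ only finitely often on a bounded interval. Only finitely many such sums occur in a bounded energy range. ∎

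### 5.2. Opaque stretches of the guide

**Definition 5.2.** The interval $[p-\ell,p+\ell]$ is *$\delta$-opaque* for $(\omega,E)$ if every solution on it satisfies
$$\|u\|_p\le\delta\max_{|n-p|\le\ell}\|u\|_n.$$

Fix $E_0\notin\mathcal E$, and let $\mathcal K$ be its set of wavenumbers. Define the bounded real sequence
$$w_j=\sum_{\kappa\in\mathcal K}e^{-2i\kappa j}.$$

**Proposition 5.1 (Bragg mirror).** *Let $\epsilon>0$ be sufficiently small, and put $\ell_0=\lceil\epsilon^{-2}\rceil$. Let $n\ge1$ and $p\in\mathbb Z$. Suppose that*
$$|E-E_0|\le\epsilon^2,\qquad|\omega_j-\epsilon w_j|\le\epsilon^2\quad\text{for }|j-p|\le n\ell_0+r.$$
*Then $[p-n\ell_0,p+n\ell_0]$ is $2^{-n}$-opaque.*

*Proof.* It suffices to treat $n=1$, since the general case follows by iterating that inequality. Suppose it fails along a sequence $\epsilon\to0$. We obtain data $p,\omega,E$ and solutions $u$, all depending on $\epsilon$, with
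$$\max_{|j-p|\le\ell_0}\|u\|_j=1,\qquad\|u\|_p>\tfrac12.$$
Below, all cell indices lie within $\ell_0/2$ of $p$. Lemma 3.1 bounds the $H^1$ norm of $\hat u$ uniformly on these cells and their neighbours.

*Local amplitudes.* Fix $\theta\in C_c^\infty(0,1)$ with integral one. Let $u_m(x)\in X_m$ be the orthogonal projection of $\hat u(x,\cdot)$. For $\kappa=\pm k_m$ define
$$\alpha_\kappa(j)=\frac12\int\theta(x-j)e^{-i\kappa x}\Big(u_m(x)+\frac{u_m'(x)}{i\kappa}\Big)dx.$$
These amplitudes are uniformly bounded, and $\alpha_{-\kappa}=\overline{\alpha_\kappa}$. For a function of the form (5.1), the formula returns its coefficients exactly.

We claim that
$$\sup_j\Big\|\hat u-\sum_{\kappa\in\mathcal K}e^{i\kappa x}\alpha_\kappa(j)\Big\|_{H^1((j-r,j+r)\times D)}\longrightarrow0.\tag{5.2}$$
Indeed, take any sequence of indices $j$ and translate them to zero. By Lemma 3.1 and a diagonal argument, a subsequence of the translates converges locally in $H^1$ to a bounded solution in the straight guide. The limit has the form (5.1), so the expression in (5.2) vanishes for it. This proves the claim.

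In particular, $\sum_\kappa|\alpha_\kappa(p)|$ is bounded away from zero. If there is no open channel, this is already a contradiction.

*Slow variation.* Take $j_1<j_2$, $\kappa=\pm k_m$ and a unit vector $\beta\in X_m$. Let $\zeta$ be the compactly supported function with
$$\zeta'=\theta(\cdot-j_1)-\theta(\cdot-j_2),$$
and put $\psi=\zeta e^{-i\kappa x}\beta$. The transverse eigenvalue equation and one integration by parts give
$$A_{0,E_0}(\hat u,\psi)=\int\zeta'e^{-i\kappa x}(u_m'+i\kappa u_m)\cdot\beta\,dx=-2i\kappa\big(\alpha_\kappa(j_2)-\alpha_\kappa(j_1)\big)\cdot\beta.$$
We also have $A_{\omega,E}(\hat u,\psi)=0$. Expand the coefficients about $(0,E_0)$, and write $B^j=B^j_{0,E_0}$. This yields
$$2i\kappa\big(\alpha_\kappa(j_2)-\alpha_\kappa(j_1)\big)\cdot\beta=\epsilon\sum_{j_1\le j<j_2}w_jB^j(\hat u,e^{-i\kappa x}\beta)+O\big(\epsilon+\epsilon^2(j_2-j_1)\big).\tag{5.3}$$
The term $O(\epsilon)$ accounts for the boundedly many sites near $j_1$ and $j_2$.

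It follows that $|\alpha_\kappa(j+1)-\alpha_\kappa(j)|\le C\epsilon$. By the Arzelà–Ascoli theorem, along a subsequence the functions
$$\tau\mapsto\alpha_\kappa(p+\lfloor\tau/\epsilon\rfloor)$$
converge locally uniformly to bounded Lipschitz functions $a_\kappa(\tau)$. These are defined on all of $\mathbb R$, because $\epsilon\ell_0\to\infty$. They do not all vanish at $\tau=0$.

*Averaging.* By (5.2) and translation covariance, the $j$th summand in (5.3) equals
$$\sum_{\kappa',\kappa''\in\mathcal K}e^{i(\kappa'-\kappa-2\kappa'')j}\,B^0\big(e^{i\kappa'x}\alpha_{\kappa'}(j),\ e^{-i\kappa x}\beta\big)+o(1),$$
uniformly in $j$. Take $j_l=p+\lfloor\tau_l/\epsilon\rfloor$ for fixed $\tau_1<\tau_2$.

If $\kappa'-\kappa-2\kappa''\notin2\pi\mathbb Z$, the partial sums of the exponential are bounded. Summation by parts then shows that this term contributes $O(\epsilon)$ to (5.3). By (N2), the only remaining term has $\kappa'=\kappa''=-\kappa$.

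Write $a=a_{k_m}$ and $S=S_m(k_m)$. In the limit we obtain
$$2ik_m\,\dot a=\overline S\,\overline a.$$
Differentiating once more, and using the symmetry of $S$, gives
$$\ddot a=\frac{S^*S}{4k_m^2}\,a.$$
The matrix on the right is positive definite by (N1), so the only solution bounded on $\mathbb R$ is $a=0$. This holds for every open channel, which contradicts the nonvanishing at $\tau=0$. ∎

## 6. Localisation for the two model problems

Fix $E_0\notin\mathcal E$. Choose $\epsilon<1$ as in Proposition 5.1, small enough that the intervals
$$I_j=[\epsilon w_j-\epsilon^2,\ \epsilon w_j+\epsilon^2]$$
all lie in a compact interval contained in $\operatorname{supp}\mu$. Put $I_*=[E_0-\epsilon^2,E_0+\epsilon^2]$.

### 6.1. Decay through a chain of mirrors

We call the box $\Lambda=[p-L,p+L]$ *$(E,\gamma)$-good* if
$$G_\Lambda(p,p-L)+G_\Lambda(p,p+L)\le e^{-\gamma L}.$$

**Lemma 6.1 (Chain estimate).** *Let $\Lambda=[p-L,p+L]$ with $L\ge R$. Suppose that $P_i=[p_i-\ell,p_i+\ell]$, $1\le i\le m$, are disjoint $\delta$-opaque intervals, listed from left to right and lying strictly between $p_0=p-L$ and $p$. Put $P_{m+1}=\{p\}$ and*
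$$\Gamma_i=\max_{n\in P_{i+1}}G_{[p_i,p+L]}(n,p_i),\qquad0\le i\le m.$$
*If all $\Gamma_i$ are finite, then*
$$G_\Lambda(p,p-L)\le(C_1\delta)^m\prod_{i=0}^m\Gamma_i.$$
*The reflected statement holds for $G_\Lambda(p,p+L)$.*

*Proof.* Let $u=(H_\Lambda-E)^{-1}f$, where $f$ is real, has norm one and is supported in cell $p_0$. Put $M_i=\max_{n\in P_i}\|u\|_n$. Then $M_1\le\Gamma_0$.

For $i\ge1$, the function $u$ is a solution on $[p_i,p+L]$ that vanishes at the right end. Lemma 3.2 and opacity give
$$M_{i+1}\le C_1\Gamma_i\|u\|_{p_i}\le C_1\delta\,\Gamma_iM_i.$$
Multiplying these inequalities proves the lemma. ∎

A mirror of given strength is very unlikely, so successive mirrors are far apart. The next proof works because (4.3) does not depend on their distance.

**Proposition 6.1 (Decay at a fixed energy).** *There is $\gamma\in(0,1]$ such that, for all large $L$ and all $E\in I_*$, a box of radius $L$ is $(E,\gamma)$-good with probability at least $4/5$.*

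*Proof.* Each $I_j$ contains one of finitely many fixed nondegenerate intervals in $\operatorname{supp}\mu$. Hence $\vartheta=\frac12\inf_j\mu(I_j)$ is positive. Write
$$\mu=\vartheta\,\mu(\,\cdot\mid I_j)+(1-\vartheta)\mu_j',$$
where $\mu'_j$ is a probability measure.

We may thus generate $\omega$ in two stages. First choose independent labels $\varsigma_j\in\{0,1\}$ with $\mathbb P(\varsigma_j=1)=\vartheta$. Then sample each $\omega_j$ from $\mu(\,\cdot\mid I_j)$ if $\varsigma_j=1$, and from $\mu_j'$ otherwise. Given the labels, the amplitudes are independent, with densities bounded by $\vartheta^{-1}\|d\mu/dt\|_\infty$.

Let $\ell=n\ell_0$, with $n$ to be chosen. Divide the left half of the box into disjoint blocks of $2\ell+2r+1$ sites. By Proposition 5.1, a block whose labels all equal one contains a $2^{-n}$-opaque interval of radius $\ell$. By the law of large numbers, there is $\gamma=\gamma(n)\in(0,1]$ such that, with probability tending to one, at least $m=\lfloor2\gamma L\rfloor$ blocks have this property. Select the first $m$.

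Conditionally on the labels, the selected positions are deterministic and Proposition 4.1 applies. The factors in Lemma 6.1 therefore satisfy
$$\mathbb P(\Gamma_i>s\mid\varsigma)\le C_2\ell/s,\qquad\mathbb E(\log^+\Gamma_i\mid\varsigma)\le1+\log(C_2\ell).$$
Here $C_2\ge1$ is independent of $n$, $L$ and $E$. By Markov's inequality, with conditional probability at least $19/20$,
$$\sum_{i=0}^m\log^+\Gamma_i\le40m\big(1+\log(C_2\ell)\big).$$

Now fix $n$ so large that
$$\log C_1-n\log2+40\big(1+\log(C_2n\ell_0)\big)\le-1.$$
Lemma 6.1 gives $G_\Lambda(p,p-L)\le e^{-m}$. The same argument applies to the right half. The total failure probability is at most $1/10+o(1)$, and $2e^{-m}\le e^{-\gamma L}$ for large $L$. ∎

### 6.2. An estimate for all energies at once

**Proposition 6.2 (Two boxes).** *There are $\gamma',c>0$ such that the following holds for all large $L$ and $|p-q|\ge3L$. On an event of probability at least $1-e^{-c\sqrt L}$, for every $E\in I_*$, at least one of the boxes of radius $L$ centred at $p$ and $q$ is $(E,\gamma')$-good.*

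*Proof.* Put $\ell=\lfloor\sqrt L/12\rfloor$. Call a box of radius $\ell$ *stable at $E'$* if it is $(E',\gamma)$-good and its spectrum is at distance at least $e^{-\ell}$ from $E'$. For $E'\in I_*$ and large $L$, this has probability at least $3/4$, by Proposition 6.1 and (4.4).

If the box is stable at $E'$ and $|E-E'|\le e^{-4\ell}$, the two resolvents differ in norm by at most $2e^{-2\ell}$. By Lemma 3.2, the box is then $2C_1e^{-\gamma\ell}$-opaque at $E$.

Each of the four halves of the two large boxes contains
$$n_L=\Big\lfloor\frac{L-1}{2\ell+2r+1}\Big\rfloor\ge\frac L{3\ell}\ge48\ell$$
small boxes that depend on disjoint sets of amplitudes. By Hoeffding's inequality, the probability that fewer than $n_L/2$ of them are stable at $E'$ is at most $e^{-n_L/8}\le e^{-6\ell}$.

Take a union bound over an $e^{-4\ell}$-net of $I_*$. Outside an event of probability $Ce^{-2\ell}$, every half contains $m=\lceil n_L/2\rceil$ disjoint $2C_1e^{-\gamma\ell}$-opaque intervals, for every $E\in I_*$.

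Next put $\eta=e^{-\gamma\ell/2}$. Call a large box *critical at $E$* if, for some subinterval $\Lambda'$ with at least $R$ elements, $\operatorname{dist}(E,\sigma(H_{\Lambda'}))<\eta$. If both boxes are critical at some $E\in I_*$, then two such subinterval operators, one from each box, have eigenvalues within $2\eta$ of each other and within distance one of $I_*$.

The two large boxes depend on disjoint sets of amplitudes. There are $O(L^4)$ pairs of subintervals, and by (3.2) each operator has $O(L)$ relevant eigenvalues. Conditioning on the first box and applying (4.4) to the second bounds the probability of such a coincidence by $CL^8\eta$.

Outside these two exceptional events, for every $E\in I_*$ one box is not critical. For that box all factors in Lemma 6.1 are at most $\eta^{-1}$. Each of its two Green's function norms is therefore at most
$$\big(2C_1^2e^{-\gamma\ell}\big)^m\eta^{-(m+1)}\le e^{-\gamma\ell m/3}\le e^{-\gamma L/18}$$
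for large $L$. The proposition follows with $\gamma'=\gamma/20$. ∎

### 6.3. Proof of Theorem 2.1

*Dynamical localisation.* Let $|p-q|$ be large, put $L=\lfloor|p-q|/3\rfloor$, and work on the event of Proposition 6.2. Let $\Lambda$ be a finite interval containing both boxes.

By Lemma 3.2, every real eigenfunction $\psi$ of $H_\Lambda$ with eigenvalue in $I_*$ satisfies
$$\|\psi\|_n\le C_1e^{-\gamma'L}\big(\|\psi\|_{n-L}+\|\psi\|_{n+L}\big)$$
for $n=p$ or for $n=q$. The Cauchy–Schwarz inequality and (3.2) give
$$\sum_{\psi:\ E_\psi\in I_*}\|\psi\|_p\|\psi\|_q\le Ce^{-\gamma'L}.$$
This bounds $\|\chi_pF(H_\Lambda)\chi_q\|$ whenever $|F|\le1$ and $F$ vanishes outside $I_*$.

As $\Lambda\uparrow\mathbb Z$, the form domains increase and their union is a form core of $H_\omega$. The resolvents, extended by zero, therefore converge strongly. Thus the bound passes to $H_\omega$ for continuous $F$ supported in the interior of $I_*$. By regularity of the spectral measures, it extends to Borel $F$ vanishing outside that interior.

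Off the event the norm is at most one. Taking expectations proves (2.1) in a neighbourhood of $E_0$, and a finite covering proves it for every compact $I\subset\mathbb R\setminus\mathcal E$.

*Pure point spectrum.* By (2.1), almost surely
$$\sum_p\sup_{t\in\mathbb R}\|\chi_pe^{-itH_\omega}1_I(H_\omega)\chi_q\|<\infty\qquad\text{for every }q.$$
The orbit of any vector $1_I(H_\omega)\chi_qf$ thus has uniformly small tails. It is also bounded in $H_0^1$, so it is relatively compact in $L^2$. By the RAGE theorem, such a vector belongs to the pure point subspace.

These vectors span a dense subspace of the range of $1_I(H_\omega)$. Countably many compact sets $I$ exhaust $\mathbb R\setminus\mathcal E$, and the countable set $\mathcal E$ carries no continuous spectrum. Hence the whole spectrum is pure point.

*Exponential decay.* By Proposition 4.1 with $\Lambda=\mathbb Z$, almost surely no point of $\mathcal E$ is an eigenvalue. Cover the remaining energies by countably many intervals $I_*$.

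By the Borel–Cantelli lemma, almost surely, for each such interval and each $p$, the event of Proposition 6.2 with $L=\lfloor|p-q|/3\rfloor$ occurs for all but finitely many $q$. Let $\psi$ be a real normalised eigenfunction with eigenvalue $E\in I_*$, and choose $p$ with $\|\psi\|_p>0$.

By Lemma 3.2, the box centred at $p$ cannot be $(E,\gamma')$-good once $L$ is large. The box centred at $q$ is therefore good, and
$$\|\psi\|_q\le C_1e^{-\gamma'\lfloor|p-q|/3\rfloor}$$
for all large $|q|$. Complex eigenfunctions are treated through their real and imaginary parts.

*Location of the spectrum.* Since $0\in\operatorname{supp}\mu$, almost surely there are arbitrarily long stretches on which all amplitudes are arbitrarily small. Let $E=\lambda_1+k^2$ with $k$ real, and let $0\neq\beta\in X_1$. Multiply $e^{ikx}\beta(y)$ by slowly varying cutoffs supported on these stretches.

The resulting functions $\hat u_n$ satisfy
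$$\|A_{\omega,E}(\hat u_n,\cdot)\|_{H^{-1}}=o\big(\|\hat u_n\|_{H^1}\big).$$
Hence $A_{\omega,E}$ is not boundedly invertible, and $E\in\sigma(H_\omega)$. ∎

**Remark 6.1.** The sign of the profile enters only through Lemma 3.3. That lemma does not apply to the shifted and curved guides of [3], which the theorem does not cover. We also do not treat atomic laws, estimate the localisation length, or decide whether (2.1) holds across the points of $\mathcal E$.
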